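\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hil}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\zd}{z^\dagger}
\newcommand{\ent}{\mathfrak s}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{On the Minimal Size of Local Observables\\ in Theories With a Factorizing S--Matrix}
\author{Claude}
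\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The model constructed from a scalar factorizing S-matrix without bound states is shown to have observables in arbitrarily small regions if and only if its scattering function is constant or of sinh-Gordon type. In these cases the modular nuclearity condition holds at all distances. In all other cases the algebras of small double cones are trivial. If the zeros of the scattering function stay away from the real axis, the minimal size of a local observable is half the critical length of the thermodynamic Bethe ansatz.
\end{abstract}

\section{Introduction}

A scattering function $S$ without bound state poles determines quantum fields on two-dimensional Minkowski space which are localized in wedges. This observation of Schroer and Wiesbrock \cite{SW}, worked out in \cite{L03}, turns the inverse scattering problem for factorizing S-matrices into a question about von Neumann algebras. Let $\M$ be the algebra of the left wedge, $\Omega$ the vacuum, and $U_s$ the spatial translation by a distance $s>0$ into the wedge. The observables in the double cone $\OO_s$ of width $s$ form the algebra
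\begin{equation}
 \A(\OO_s)=\M\cap\M_s',\qquad \M_s:=U_s\M U_s^*\subset\M ,
\end{equation}
and one has to decide whether it contains more than the multiples of the identity. Buchholz and Lechner \cite{BL} showed that it does if the map
\begin{equation}\label{xi}
 \Xi(s):\M\longrightarrow\Hil,\qquad \Xi(s)A:=\Delta^{1/4}U_sA\Omega
\end{equation}
is nuclear, where $\Delta$ is the modular operator of $(\M,\Omega)$. This is the modular nuclearity condition of \cite{BDL}.

The condition holds for all $s>0$ if $S=1$ \cite{BL} and if $S=-1$ \cite{L05}. For regular scattering functions, {\em i.e.} those which are bounded and analytic slightly beyond the physical strip, it was stated in \cite{L08} for large $s$, and for all $s$ if $S(0)=-1$. One of the estimates used there had to be corrected later. The revised analysis of Alazzawi and Lechner \cite{AL} gives nuclearity for regular $S$ with $S(0)=-1$ beyond some minimal distance. To our knowledge it has remained open, for every non-constant $S$, whether small double cones contain observables ({\em cf}.\ \cite{BC2,BC3}). For the sinh-Gordon model, Kozlowski \cite{K} proved by other means that the form factor series of spacelike two-point functions converge.

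In the present article we answer this question for all scalar scattering functions. The answer is given by the thermodynamic Bethe ansatz (TBA) \cite{YY,Z}. Let $R_*\in[0,\infty]$ be the smallest circumference above which the TBA equation of $S$ has a real solution. It is known, largely from numerical work, that CDD factors can make $R_*$ positive, and this is interpreted as a Hagedorn transition \cite{MS,CFLNZ,CNS}. We prove that
\[
 \A(\OO_s)=\C1\qquad\text{for }s<R_*/2 .
\]
If the zeros of $S$ keep a positive distance from the real axis, as they do for regular $S$ and for $S=\pm e^{ia\sinh\te}$, then $R_*$ is finite and this threshold is sharp. For $s>R_*/2$ the inclusion $\M_s\subset\M$ is split and $\A(\OO_s)$ is a type III$_1$ factor, and for $s>R_*$ the map $\Xi(s)$ is nuclear. Finally, $R_*=0$ precisely for
\begin{equation}\label{list}
 S=1,\qquad S=-1,\qquad S(\te)=\frac{\sinh\te-i\beta}{\sinh\te+i\beta}\quad(\beta>0).
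\end{equation}
The last family consists of the sinh-Gordon models ($\beta\le1$) and the staircase models ($\beta>1$). Thus the result of \cite{L05} extends to this family, and to no other non-constant scattering function.

Both bounds come from one count of states. Up to negligible errors, wedge locality confines the boost frequency of the $i$-th particle to an interval of length $\sum_l\delta'(\te_i-\te_l)$, where $\delta$ is the scattering phase. The number of such states of energy $E$ grows like $e^{R_*E}$. To prove triviality, we use these states to approximate the vacuum projection by operators localized outside of $\OO_s$. This criterion is taken from \cite{LS,CL}; see \cite{LTU} for trivial relative commutants in free products. The approximants are sums of products of left and right Wick words, similar to those in Nou's work on $q$-deformed algebras \cite{N}. A link between a maximal temperature and a minimal splitting distance was found for free fields in \cite{DDFL}.

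Section two introduces the models and the length $R_*$. The nuclearity estimate is derived in section three, and the states needed for the converse are constructed in section four. In section five these results are applied to the local algebras, and summarized in Theorem \ref{main}. The questions left open are listed in the Conclusions.

\section{Wedge Algebras and the Critical Length}

We put the mass equal to $1$. The letters $C,c$ denote positive constants which may change from line to line, and $1(\cdot)$ denotes a spectral projection.

A scattering function is a bounded continuous function $S$ on the strip $0\le\im\zeta\le\pi$ which is analytic in the interior and satisfies
$\overline{S(\te)}=S(\te)^{-1}=S(-\te)=S(\te+i\pi)$ for real $\te$. We write
\[
 \sigma:=S(0)=\pm1,\qquad S(\te)=\sigma e^{i\delta(\te)},\qquad \varphi:=\delta'/2\pi ,
\]
with $\delta$ odd and real analytic. As a function of $\sinh\zeta$, $S$ is inner in the upper half plane and continuous up to the real axis. Let $z_k$ be its zeros there; they are symmetric under $z\mapsto-\bar z$. The canonical factorization gives, with some $a\ge0$,
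\begin{equation}\label{phi}
 2\pi\varphi(\te)=\cosh\te\,\Big(a+\sum_k\frac{2\im z_k}{(\sinh\te-z_k)(\sinh\te-\bar z_k)}\Big).
\end{equation}
So $\int\varphi$ is the number of the $z_k$ if $a=0$, and is infinite if $a>0$. If $S$ is not constant, then $\varphi(\te)\ge ce^{-|\te|}$, and $|S|<1$ in the open strip.

We call $S$ {\em tame} if its zeros in the strip have positive distance from the real axis. Regular scattering functions are tame. For tame $S$,
\begin{equation}\label{tame}
 \varphi(\te)\le C\cosh\te,\qquad |\varphi(\zeta)-\varphi(\te)|\le C|\zeta-\te|\,\varphi(\te)\qquad(\te\in\R,\ |\zeta-\te|\le c).
\end{equation}
The first bound follows from $\im z_k\ge c|z_k|$. For the second, the identity $\sinh\zeta-\sinh\zeta'=2\cosh\frac{\zeta+\zeta'}2\sinh\frac{\zeta-\zeta'}2$ shows that the terms of \eqref{phi} have uniformly bounded logarithmic derivatives in a strip around $\R$.

We recall the model from \cite{L03,BL,L08}. Its Hilbert space is $\Hil=\bigoplus_n\Hil_n$, where $\Hil_n\subset L^2(\R^n)$ is the range of the projection
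\begin{equation}\label{Pn}
 (P_nf)(\te)=\frac1{n!}\sum_{\mathsf p\in\mathfrak S_n}f(\te_{\mathsf p(1)},\dots,\te_{\mathsf p(n)})
 \prod_{i<l,\ \mathsf p(i)>\mathsf p(l)}S(\te_{\mathsf p(i)}-\te_{\mathsf p(l)}).
\end{equation}
We write $[f]:=\sqrt{n!}\,P_nf$, and $\DD$ for the vectors of finite particle number. The Zamolodchikov operators satisfy $\zd(h_1)\cdots\zd(h_n)\Omega=[h_1\otimes\dots\otimes h_n]$, the usual bounds in terms of the square root of the particle number, and
\begin{equation}\label{zf}
 z(\te)z(\te')=S(\te-\te')z(\te')z(\te),\qquad
 z(\te)\zd(\te')=S(\te'-\te)\zd(\te')z(\te)+\delta_0(\te-\te').
\end{equation}
Multiplication by $Y(\te):=\prod_{i<l}e^{i\delta(\te_l-\te_i)/2}$ maps the Bose ($\sigma=1$) or Fermi ($\sigma=-1$) Fock space unitarily onto $\Hil$. In terms of the ordinary creation operators,
$[Y\,h_1\otimes\dots\otimes h_n]=Y\,a^*(h_1)\cdots a^*(h_n)\Omega$. On $\Hil_n$ we put
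\[
 H=\sum_i\cosh\te_i,\qquad K=-i\sum_i\partial_{\te_i},\qquad U_s=\exp\Big(is\sum_i\sinh\te_i\Big).
\]
For $h$ in the Hardy space $H^2$ of the strip, let $\phi(h):=\zd(h)+z(h(\cdot+i\pi))$. The algebra $\M$ is generated by the unitaries $e^{i\phi(h)}$ with $h(\te+i\pi)=\overline{h(\te)}$. It is a type III$_1$ factor with cyclic and separating vector $\Omega$, and its modular data are
\[
 \Delta=e^{-2\pi K},\qquad (J\Psi)_n(\te_1,\dots,\te_n)=\overline{\Psi_n(\te_n,\dots,\te_1)} .
\]
Hence $\Xi(s)A=e^{-sH}\Delta^{1/4}A\Omega$. Note also that $\|\Delta^{1/4}A\Omega\|\le\|A\|$.

Let $\EE_n$ be the space of entire functions on $\C^n$ which, for some $c>0$, are $O(e^{-c|\re\zeta|^2})$ on every tube with bounded base. For $f\in\EE_n$, formula \eqref{Pn} defines $\Psi=[f]$ at all points with $\im\zeta_1\le\dots\le\im\zeta_n\le\im\zeta_1+\pi$. For such $f$, and for products $f$ of $H^2$ functions, we define on $\DD$ the Wick product
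\begin{equation}\label{wick}
 W(\Psi):=\frac1{\sqrt{n!}}\sum_{k=0}^n\binom nk\int\! d^n\te\,\Psi(\te_1,..,\te_k,\te_{k+1}+i\pi,..,\te_n+i\pi)\,
 \zd(\te_1)\cdot\cdot\,\zd(\te_k)z(\te_{k+1})\cdot\cdot\, z(\te_n).
\end{equation}
Then $W(\Psi)\Omega=\Psi$, and the adjoint of $W(\Psi)$ on $\DD$ is $W(J\Delta^{1/2}\Psi)$. With $S_\eta:=S(\cdot-\eta)$, the relations \eqref{zf} and crossing symmetry give
\begin{multline}\label{rec}
 \phi(h)\,W[h_1\otimes\dots\otimes h_n]=W[h\otimes h_1\otimes\dots\otimes h_n]\\
 +\sum_l\int d\eta\,h(\eta+i\pi)h_l(\eta)\,W[S_\eta h_1\otimes\dots\otimes S_\eta h_{l-1}\otimes h_{l+1}\otimes\dots\otimes h_n].
\end{multline}
By induction, these Wick products are integrals of field polynomials, and conversely. Every $f\in\EE_n$ is an absolutely convergent integral of products of the $H^2$ functions $e^{ik\zeta-c\zeta^2}$. It follows that each $W(\Psi)$ commutes with $\M'$ in matrix elements between vectors of $\DD$, and commutes on $\DD$ with each $JW(\Psi')J$.

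The next lemma is a variant of the form factor bounds in \cite{L08,BC2}. We split $n$ variables into the first $j$ and the remaining ones, write $K=K'+K''$ accordingly, and regard functions as kernels of operators between the two groups.

\begin{lemma}\label{tail}
Let $A\in\M$, let $\xi$ be the $n$-particle component of $\Delta^{1/4}A\Omega$, and let $t>0$. Then the kernels $1(K'\ge t)\xi$ and $1(K''\le-t)\xi$ have operator norm at most $2\cdot3^n\sqrt{n!}\,e^{-\pi t/2}\|A\|$.
\end{lemma}

\begin{proof}
We use the normal ordered expansion of \cite{BC1}. Its coefficients $a_{kl}:\Hil_l\to\Hil_k$ are determined from the blocks $A_{kl}:\Hil_l\to\Hil_k$ of $A$ by
\[
 A_{kl}=\sum_{r\ge0}\frac{\sqrt{k!\,l!}}{r!}\,P_k(a_{k-r,l-r}\otimes1_r).
\]
Induction gives $\|a_{kl}\|\le3^{\min(k,l)}\|A\|$. If $A$ is a Wick product, \eqref{wick} shows that $e^{-\pi K''}(A\Omega)_n$ is $\sqrt{n!}\binom nj^{-1}$ times the kernel of $a_{j,n-j}$, with the second group of variables reversed.

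Test this identity with $F\otimes G$, where $G$ has compact Fourier support. Both sides are then ultraweakly continuous linear functionals of finitely many blocks of $A$. So the identity extends to field polynomials by \eqref{rec}, to products of the $e^{i\phi(h)}$ because their power series converge in norm on each $\Hil_l$, and finally to $\M$.

Thus $e^{\pi(K'-K'')/2}\xi$ has operator norm at most $3^n\sqrt{n!}\|A\|$. The two vectors $e^{\pm\pi(K'+K'')/2}\xi$ have norm at most $\|A\|$. The first claim follows by splitting according to the sign of $K''$, and the second by splitting according to the sign of $K'$.
\end{proof}

Let $g(u):=-\sigma\log(1-\sigma e^u)$, with $g(u):=\infty$ for $u\ge0$ if $\sigma=1$. This function is convex and increasing. The entropy of $\rho$ particles in $r$ modes is
\[
 \ent(r,\rho):=\inf_u\big(rg(u)-\rho u\big).
\]
It is homogeneous of degree one and increasing in $r$, and it equals $-\infty$ if $\sigma=-1$ and $\rho>r$. For integers $r\ge1$ and $\rho\ge0$, the number of Bose or Fermi configurations lies between $e^{\ent}/(r+\rho+1)^2$ and $e^{\ent}$.

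\begin{definition}
The critical length $R_*\in[0,\infty]$ of $S$ is the infimum of all $R>0$ for which the TBA equation
\begin{equation}\label{tba}
 L=g(\varphi*L-R\cosh)
\end{equation}
has a measurable solution $L\ge0$ which is finite almost everywhere.
\end{definition}

\begin{lemma}\label{TBA}
\begin{itemize}
\item[a)] $R_*=0$ if and only if $S$ is one of the functions \eqref{list}.
\item[b)] If $S$ is tame, then $R_*<\infty$. For every $R>R_*$ there is then a $C^1$ function $u$ such that $g(u)$ is bounded, $|u'|\le C\cosh$, and $\varphi*g(u)\le u+R\cosh$.
\item[c)] If $0<R<R_*$, there are $\eta>0$ and a step function $\rho\ge0$ of compact support with $\int\rho=1$, $\int\rho\sinh=0$ and
\[
 \int\ent\big((1-\eta)\,\varphi*\rho,\rho\big)>R\int\rho\cosh .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Iteration from $L=0$ shows that \eqref{tba} has a minimal solution as soon as it has a supersolution. The constant $S$ are trivial, so let $\varphi\ge ce^{-|\te|}$. Every solution then satisfies $\int Le^{-|\te|}<\infty$ and $L\ge g(-R\cosh)$.

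Suppose $\sigma=-1$ and $\int\varphi>1$. Put $\rho_0(\te)=\cos(\pi\te/2\Lambda)$ on $[-\Lambda,\Lambda]$ and $\rho_0=0$ elsewhere. For large $\Lambda$ we have $\varphi*\rho_0>(1+c)\rho_0$. To see this, truncate $\varphi$ to a fixed large interval and use that $\rho_0$ dominates the cosine on $[-3\Lambda,3\Lambda]$. Since $g(u)\ge u$, integrating \eqref{tba} against $\rho_0$ gives
\begin{equation}\label{test}
 c\int\rho_0L\le R\int\rho_0\cosh .
\end{equation}

a) For small $R$, the bound $L\ge g(-R\cosh)$ contradicts \eqref{test}. If $\sigma=1$, it contradicts the necessary condition $\varphi*L\le R\cosh$. By \eqref{phi}, only the third family in \eqref{list} remains. There $\varphi$ is an even probability density with $\varphi\le Ce^{-|\te|}$. Let $v$ be its variance and $u(\te):=v^{-1}(\Lambda^2-\te^2)$, so that $\varphi*u=u-1$. Since $g(u)\le u+u_-+\log2$,
\[
 \varphi*g(u)\le u+\varphi*u_-\le u+C\cosh\te\int_\Lambda^\infty(t^2-\Lambda^2)e^{-t}dt .
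\]
So for any $R>0$, $g(u)$ is a supersolution when $\Lambda$ is large.

b) By \eqref{tame}, $g(-\cosh)$ is a supersolution for large $R$. Let $L$ solve \eqref{tba} at some $R_1<R$, and put $u:=\varphi*L-R\cosh$. Then $g(u)\le L$, which gives the last inequality. By \eqref{tame}, $\varphi*L$ has bounded logarithmic derivative. If $\sigma=1$, then $u\le R_1-R<0$. If $\sigma=-1$, then $u\le0$ outside a compact set. Otherwise $L\ge\varphi*L-R_1\cosh\ge c\cosh$ on infinitely many disjoint intervals of fixed length, contradicting $\int Le^{-|\te|}<\infty$. In both cases $g(u)$ is bounded and $|u'|\le C\cosh$.

c) The two normalizations can be arranged by scaling $\rho$ and by translating it so as to minimize $\int\rho\cosh$. So suppose that the inequality fails for all $\eta$ and all step functions, and let $R<R'<R_*$.

Divide $[-k,k]$ into intervals of length $2^{-k}$. Let $\varphi_k$ be the integral operator on $[-k,k]$ whose kernel on each square is $1-1/k$ times the minimum of $\varphi(\te-\te')$. Let $\cosh_k$ be the step function given by the maxima of $\cosh$. For step functions $\rho,u$ on this partition, our assumption implies
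\[
 \max_{\rho\ge0,\,\int\rho=1}\ \inf_u\int\rho\,\big(\varphi_kg(u)-u-R\cosh_k\big)\le0 .
\]
The integral is linear in $\rho$ and convex in $u$. The minimax theorem therefore gives a $u$ with $g(u)$ finite and $\varphi_kg(u)\le u+R'\cosh_k$. Hence $L=g(\varphi_kL-R'\cosh_k)$ has a finite minimal solution $L_k$ on $[-k,k]$.

The $L_k$ increase to a solution $L$ of \eqref{tba} at $R'$, with values in $[0,\infty]$. If $\sigma=1$, then $\varphi*L\le R'\cosh$. If $\sigma=-1$, then $\int\varphi>1$ by a), and for each translate of $\rho_0$ a bound like \eqref{test} holds for $L_k$, uniformly in large $k$. In both cases $L$ is locally integrable, contradicting $R'<R_*$.
\end{proof}

\section{Nuclear Maps on $S$-Symmetric Fock Space}

For $0<p\le1$, a map $\Xi:\M\to\Hil$ is called $p$-nuclear if $\Xi=\sum_k\rho_k(\cdot)\Psi_k$ with $\rho_k\in\M^*$, $\Psi_k\in\Hil$ and $\sum_k\|\rho_k\|^p\|\Psi_k\|^p<\infty$. Nuclearity is the case $p=1$.

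\begin{proposition}\label{upper}
Let $S$ be tame, and let $p,s>0$ satisfy $ps>R_*$. Then
\begin{equation}\label{dec}
 \Xi(s)A=\mathsf T\,\Delta^{1/4}A\Omega+\sum_k\rho_k(A)\Psi_k ,
\end{equation}
where $\mathsf T$ is an operator of Schatten class $p$, $\|\Psi_k\|\le1$, and the $\rho_k$ are normal functionals with $\sum_k\|\rho_k\|^q<\infty$ for all $q>0$. In particular, $\Xi(s)$ is $p$-nuclear if $p\le1$.
\end{proposition}

The estimates in \cite{L08,AL} use the modulus of $S$ near the real axis. Here the phase of $S$ is kept, and it fixes the number of modes available to each particle. We now prove the Proposition.

Fix a small $\eta>0$, and then $\ell>0$ small compared to $\eta$. Choose a real window function $\chi$ with
\begin{equation}\label{window}
 \operatorname{supp}\chi\subset[-\tfrac{1+\eta}2,\tfrac{1+\eta}2],\qquad \sum_{a\in\Z}\chi(x-a)^2=1,\qquad |\chi^{(r)}|\le C^rr!^{3/2}.
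\end{equation}
The functions
\[
 e_{a,k}(\te)=((1+\eta)\ell)^{-1/2}\chi(\te/\ell-a)\,e^{ik\te},\qquad a\in\Z,\quad k\in\frac{2\pi}{(1+\eta)\ell}\Z,
\]
form a Parseval frame of $L^2(\R)$. We call $(a,k)$ a mode in the cell $a$. Let $V$ be multiplication by $\overline Y$, followed by the second quantization of $h\mapsto(\langle e_{a,k},h\rangle)_{a,k}$. It is an isometry of $\Hil$ into a Bose or Fermi Fock space, whose occupation number basis is labelled by the configurations $I=\{(a_1,k_1),\dots,(a_n,k_n)\}$. Put
\[
 x_i=a_i\ell,\quad E_I=\sum_i\cosh x_i,\quad w_i=\sum_l\delta'(x_i-x_l),\quad
 \Theta_I=\sum_i\big(|k_i|-\tfrac{1+\eta}2w_i\big)_+ ,
\]
and $\rho_I(A):=(V\Delta^{1/4}A\Omega)_I$. These functionals are normal, with $\|\rho_I\|\le1$. We have $n\le E_I$, $|x_i|\le\log2E_I$ and, by \eqref{tame}, $w_i\le CE_I^2$.

\begin{lemma}\label{excess}
For $I\ne\emptyset$, $\ \|\rho_I\|\le(2E_I)^{CE_I}\exp(-c\,\Theta_I^{2/3})$.
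\end{lemma}

\begin{proof}
We may assume that $\Theta_I$ is large. Suppose that the particles with $k_i>\frac{1+\eta}2w_i$ contribute at least half of $\Theta_I$, and number them $1,\dots,j$. In the opposite case one places those with $k_i<-\frac{1+\eta}2w_i$ last and argues in the same way with $K''$. With $G:=Y\,e_{a_1,k_1}\otimes\dots\otimes e_{a_n,k_n}$ and $\xi$ as in Lemma \ref{tail}, we have $|\rho_I(A)|\le\sqrt{n!}\,|\langle G,\xi\rangle|$.

Translate the first $j$ variables by $t$. The phase $\vartheta(t)$ of $G$ has derivative
\[
 \vartheta'(t)=\sum_{i\le j}k_i-\frac12\sum_{i\le j<l}\delta'(\te_l-\te_i-t).
\]
Let $b$ be its value at $\te=x$, $t=0$, and let $w=\sum_{i\le j}w_i$. Then $b\ge(\Theta_I+\eta w)/2$. By \eqref{tame}, $|\vartheta'(t)-b|\le C\ell w\le b/20$ for $\te\in\operatorname{supp}G$ and complex $|t|\le\ell$.

Take $q=\lfloor cb^{2/3}\rfloor$ with $c$ small, and let $r\le q$. Cauchy's estimate on the circle $|t|=20q/b$ bounds the $r$-th derivative of $e^{i\vartheta(t)-ibt}$ at $0$ by $e^q(b/20)^r$. By \eqref{window}, the $r$-th derivative of the product of the windows is at most $2^j(Cq^{3/2})^r\le2^j(b/20)^r$. Hence $\|(K'-b)^qG\|\le2^n(eb/10)^q$, and so
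\[
 \|1(K'<b/2)G\|\le2^n(e/5)^q .
\]

For the other part we use Lemma \ref{tail}:
\[
 |\langle G,1(K'\ge b/2)\xi\rangle|\le2\cdot3^n\sqrt{n!}\,e^{-\pi b/4}\|G\|_{\rm tr}\|A\| ,
\]
where $\|G\|_{\rm tr}$ is the trace norm of $G$ as a kernel. The plane waves do not affect this norm. If $G_0$ denotes $G$ without them, a Fourier expansion in the first $j$ variables gives $\|G\|_{\rm tr}\le C^j\|\prod_{i\le j}(1+\partial_i)G_0\|$. By \eqref{tame} and Cauchy's estimate with radii $cE_I^{-3}$, this is at most $(CE_I^3)^n$. Adding the two parts proves the Lemma.
\end{proof}

On the cell $a$ we have $\cosh\te\ge e^{-\ell}\cosh a\ell$. Let $\mathsf t$ be the diagonal operator with entries $t_I=\exp(-se^{-\ell}E_I)$. Then $\mathsf t^{-1}Ve^{-sH}$ is a contraction. Denoting its adjoint by $\mathsf C$, we obtain $e^{-sH}=\mathsf C\,\mathsf t\,V$.

Let $\mathcal I_0$ be the set of configurations with $\Theta_I\le E_I^{7/4}$, and put $\mathsf T:=\mathsf C\,\mathsf t\,1(I\in\mathcal I_0)V$. The remaining configurations give the sum in \eqref{dec}. Among them, those with $\Theta-1<\Theta_I\le\Theta$ have $E_I\le\Theta^{4/7}$. Both their number and the prefactor in Lemma \ref{excess} are therefore at most $\exp(C\Theta^{4/7}\log\Theta)$. As $4/7<2/3$, the sum of the $\|\rho_I\|^q$ over $I\notin\mathcal I_0$ converges for every $q>0$.

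It remains to count the $I\in\mathcal I_0$ with $E-1<E_I\le E$, for large $E$. Only $O(\log E)$ cells can be occupied, so their occupation numbers $n_a$ can be chosen in $e^{o(E)}$ ways. At most $E^{7/8}$ particles have $|k_i|>\frac{1+\eta}2w_i+E^{7/8}$. Since $|k_i|\le CE^2$, these also account for only $e^{o(E)}$ choices. In the cell $a$, the other $n_a'\le n_a$ particles are confined to
\[
 N_a\le(1+\eta)^2\ell\sum_{a'}n_{a'}\,\varphi(a\ell-a'\ell)+CE^{7/8}
\]
modes. Choose $R$ with $R_*<R<ps$, take $u$ from Lemma \ref{TBA}\,b), and let $u_a$ be the minimum of $u$ on $|\te-a\ell|\le\ell/2$. By \eqref{tame},
\[
 \ell\sum_a\varphi(a\ell-a'\ell)\,g(u_a)\le(1+C\ell)\,(\varphi*g(u))(a'\ell).
\]
Moreover $u$ is bounded above, $u_a\ge u(a\ell)-C\ell\cosh a\ell$, and $\varphi*g(u)\le C\cosh$. The logarithm of the number of configurations is therefore at most
\[
 \sum_a\big(N_ag(u_a)-n_a'u_a\big)+o(E)\le\sum_an_a\big(\varphi*g(u)-u\big)(a\ell)+C\eta E+o(E)\le(R+C\eta)E+o(E).
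\]
Here $C$ is independent of $\eta$ and $\ell$. If $\eta$ is so small that $R+C\eta<pse^{-\ell}$, then $\sum_{I\in\mathcal I_0}t_I^p<\infty$. So $\mathsf T$ is of Schatten class $p$, and Proposition \ref{upper} is proved. \hfill$\square$

\section{Wedge-Local Vectors of Large Entropy}

We now show that the states just counted can be created in a wedge, with small vacuum polarization. In this section $S$ need not be tame.

Call $\la\in(\frac\pi8\Z\cap[-\pi,\pi])^n$ {\em admissible} if $\la_1\le\dots\le\la_n\le\la_1+\frac{3\pi}4$. We always consider $\la$ together with a value $\la_0$ which is taken by $n-j\ge n/5$ of its components. The corresponding variables are called the {\em main} variables, and the other $j$ the {\em stray} variables. For the main variables we put $H_\pm:=\sum e^{\pm\te_l}$ and $\mathsf M:=(H_+H_-)^{1/2}$. The mass $\mathsf M$ is boost invariant and at most equal to their energy. Given $\xi_1,\dots,\xi_d\in[\EE_n]$ and a function $w$ of the main variables, define
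\[
 N(\la,w)^2:=\int d\te_{\rm stray}\ \sup_{v\in\C^d,\,|v|=1}\ \int d\te_{\rm main}\,\Big|w\sum_Iv_I\,\xi_I(\te+i\la)\Big|^2 .
\]

\begin{proposition}\label{lower}
Let $0<2s<R_*$. There are $c,\mathsf e>0$ and, for a sequence of particle numbers $n\to\infty$, vectors $\xi_1,\dots,\xi_d\in[\EE_n]$ such that, with $E:=\mathsf en$,
\begin{equation}\label{size}
 d\ge e^{2sE+cn},\qquad Z:=\sum_I\|e^{-sH/2}\xi_I\|^2\ge d\,e^{-sE-o(n)},
\end{equation}
and, uniformly in all admissible $\la$,
\begin{equation}\label{mixed}
 N(\la,1)\le e^{-cnj+o(n)},\qquad N(\la,e^{-s\mathsf M/2})\le e^{-sE/2-cnj+o(n)} .
\end{equation}
\end{proposition}

These properties are preserved under $\xi_I\mapsto J\xi_I$. The proof starts from compactly supported wave packets, makes them analytic, passes to a large subspace, and finally localizes the spectrum of $K$.

\medskip\noindent{\em Wave packets.}
Take $\eta,\rho$ from Lemma \ref{TBA}\,c) with $R=2s$, and put $\mathsf e:=\int\rho\cosh=\int\rho\,e^{\pm\te}$. We fix small numbers $\gamma,\epsilon>0$ and then a large integer $M$. Let $\nu\to\infty$ and $\ell:=\nu^{-2/3}$.

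Fill the steps of $\operatorname{supp}\rho$ with adjacent intervals of length $(1+\gamma)\ell$, again called cells, with centres $x_a$. Let $n_a$ be the largest multiple of $M$ not exceeding $(1+\gamma)\ell\nu\rho(x_a)$. Then $n:=\sum n_a=\nu+o(\nu)$ and $n_a\le Cn^{1/3}$. Take $\chi$ as in \eqref{window}, with $\gamma$ in place of $\eta$. The modes
\[
 \ell^{-1/2}\chi\big((\te-x_a)/\ell\big)\,e^{ik\te},\qquad k\in2\pi\Z/\ell,
\]
are now orthonormal. Put $w_a:=\sum_{a'}n_{a'}\delta'(x_a-x_{a'})=2\pi n\,(\varphi*\rho)(x_a)+o(n)$. For $\alpha=1,\dots,M$, the $\alpha$-th {\em band} of the cell $a$ consists of the modes with
\[
 \frac{\alpha-1}M\le\frac12-\frac k{w_a-\epsilon n}<\frac\alpha M .
\]
A label $I$ is a choice of $n_a/M$ modes from every band of every cell, with repetitions allowed if $\sigma=1$. For small $\gamma$ and $\epsilon$, each band has at least $(1-\eta)(1+\gamma)\ell\nu(\varphi*\rho)(x_a)/M$ modes. The number $d$ of labels therefore satisfies
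\[
 \log d\ge n\int\ent\big((1-\eta)\varphi*\rho,\rho\big)-o(n)\ge2sE+cn .
\]

List the modes of $I$ as $e_1,\dots,e_n$ in order of increasing $\alpha$, with centres $x_i$ and frequencies $k_i$. For $O\subset\{1,\dots,n\}$ let $\NN_O:=\|\prod_{l\in O}a^*(e_l)\Omega\|$, and let $\NN$ be this number for the full set. For disjoint sets, $\NN_O\NN_{O'}\le\NN_{O\cup O'}$. The vectors
\[
 \psi_I:=[f_I^0],\qquad f_I^0:=\NN^{-1}\,Y\,e_1\otimes\dots\otimes e_n,
\]
are orthonormal, and $H=E+o(n)$ on their supports. The local frequency of $f_I^0$ in the $i$-th variable, at the point $x$, is
\begin{equation}\label{kappa}
 \kappa_i:=k_i+\frac12\sum_l\operatorname{sgn}(i-l)\,\delta'(x_i-x_l)=\epsilon\Big(i-\frac{n+1}2\Big)+O(n/M).
\end{equation}
This holds because all $M$ groups of $n/M$ consecutive particles occupy the cells in the same way. The constant in $O(n/M)$ does not depend on $M$.

On the vectors considered here, a creation operator supported in one cell has norm at most $Cn^{1/6}$ times the norm of its argument. Since $K$ commutes with $Y$ and $\sum k_i=\sum\kappa_i$, it follows that
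\begin{equation}\label{Kpsi}
 \|K\psi_I\|\le\Big|\sum_i\kappa_i\Big|+Cn^{7/6}/\ell\le Cn^2/M .
\end{equation}
Say that a function on a cell is of {\em type} $(m,\beta)$ if it differs by at most $(e^\beta-1)m$ from a constant of modulus at most $m$. In a product of such functions, the $m$ multiply and the $\beta$ add. If $u_l$ is of type $(m_l,\beta)$ on the cell of $e_l$, then expanding around the constants and using the same norm bound gives
\begin{equation}\label{cell}
 \Big\|\prod_{l\in O}a^*(u_le_l)\Omega\Big\|\le\NN_O\,e^{Cn^{1/6}\beta|O|}\prod_{l\in O}m_l .
\end{equation}

\medskip\noindent{\em Smoothing.}
Let $T:=\epsilon n/2000$. Let $\varrho$ be a function whose Fourier transform is smooth, supported in $(-1,1)$ and equal to $1$ near $0$. Put $Q(t):=T\varrho(Tt)e^{-Tt^2}$, let $Q_i$ be convolution with $Q(t)e^{i\kappa_it}$ in the $i$-th variable, and define
\[
 f_I:=Q_1\cdots Q_nf_I^0\in\EE_n .
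\]
We choose $\epsilon$ so small that, for $x,x'\in\operatorname{supp}\rho$ and $\frac\pi9\le\im(z-z')\le\frac{8\pi}9$,
\begin{equation}\label{cross}
 |S(z-z')|\le\exp\Big(-\pi\epsilon+\frac T{4n}\big((\re z-x)^2+(\re z'-x')^2\big)\Big).
\end{equation}
This is possible: the right hand side exceeds $1$ unless $z-z'$ lies in a compact subset of the open strip which does not depend on $\epsilon$, and on that set $\max|S|<1$.

Let $\mu$ be any permutation of $\la-\la_0$, with $\la$ admissible, and let $B:=\{i:\mu_i\ne0\}$, so that $|B|=j$. For complex $z_i$, $i\in B$, with $|\im z_i-\mu_i|\le1/100$, put
\[
 F_\mu^I(z_B):=\Big[f_I(z)\prod_{i<l,\ \mu_i>\mu_l}S(z_i-z_l)\Big]\in\Hil_{n-j} .
\]
The bracket refers to the main variables $z_l=\te_l\in\R$, $l\notin B$.

\begin{lemma}\label{smooth}
Uniformly in $I$, we have $\|[f_I]-\psi_I\|\le C/n$. For $w=1$ and for $w=e^{-s(H_\pm-E)/2}$,
\[
 \|wF_\mu^I(z_B)\|\le e^{-\epsilon nj/50+o(n)}\prod_{i\in B}e^{-(\re z_i)^2}.
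\]
\end{lemma}

\begin{proof}
Put $y_i:=\re z_i-x_i$. Up to a factor bounded by $C^je^{o(n)}$, a weight $w\ne1$ is the product of the bounded functions $\exp(-s(e^{\pm\te_l}-e^{\pm x_l})/2)$, $l\notin B$. We replace it by this product.

For $i\in B$, write $Q_i$ as an integral over a point $\te_i'$ of the cell of $e_i$. We first fix these points and leave out the factors $Q(z_i-\te_i')e^{i\kappa_i(z_i-\te_i')}e_i(\te_i')$. For the main variables we expand
\[
 \prod_{l\notin B}Q_l=\sum_D\prod_{l\in D}(Q_l-1),
\]
where $D$ runs through the subsets of $B^c$, and put $O:=B^c\setminus D$. In each term we pass to the Bose or Fermi picture by multiplying with the function $\overline Y$ of the main variables. At the cost of a factor $n^{|D|/2}$, we symmetrize only in the variables $\te_O$. For fixed $\te_D$, the term then equals
\begin{equation}\label{Dterm}
 \int\prod_{l\in D}\big(T\varrho(Tt_l)-\delta_0(t_l)\big)\prod_{l\in D}\ell^{-1/2}\chi\Big(\frac{y_l-t_l}\ell\Big)\,\mathcal F(t)\,dt,
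 \qquad \mathcal F(t)=\frac{b(t)}{\NN}\prod_{l\in O}a^*(u_le_l)\Omega .
\end{equation}
Here $u_l$ collects the weight of $\te_l$, its $S$-factors with $B$, and the phases $e^{\pm i\delta/2}$ from $Y$ and $\overline Y$ which couple it to $B\cup D$. These phases are normalized to $1$ at $\te_l=x_l$. The scalar $b(t)$ contains everything else.

The function $\mathcal F$ is holomorphic in the polydisc $|t_l-y_l|\le2\ell$, and we bound it there. The $t$-dependence of $b$ comes from the $e^{-Tt_l^2}$ and from the product of $e^{i\sum\kappa_lt_l}$ with the phase of $f_I^0$ at $(\te_B',\te_D-t,x_O)$. By the definition of $\kappa_l$, this product has logarithmic derivatives of size $O(n\ell)$. As $n\ell^2\le1$, these factors are together bounded by $\prod_{l\in D}Ce^{-9Ty_l^2/10}$.

Call $i\in D$ {\em far} if $y_i^2\ge8n/T$, and omit for the moment the phases from $\overline Y$ which involve a far variable. In the remaining phases, the argument of $\delta$ stays near a fixed compact real interval. For $i\in D$ not far, the two phases coupling $i$ and $l$ combine to a second difference of $\delta$, of size $O(\ell|t_i|)$. For far $i$ the single phase is $O(\ell)=O(\ell|y_i|)$. Each $S$-factor varies by $O(\ell)$ on a cell. Hence $u_l$ is of type $(m_l,\beta)$, where $m_l$ is the product of the bounds \eqref{cross} for its $S$-factors at $\te_l=x_l$, and
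\[
 \beta=C\ell\Big(j+\sum_{i\in D}(|y_i|+\ell)\Big),
\]
with an additional $C\ell$ if $w\ne1$.

If there are $r$ far indices, they cut $O$ into at most $r+1$ intervals. On each of these, the omitted phases act as a second quantized unitary. We apply \eqref{cell} to each interval. Symmetrizing across the intervals costs at most $(r+1)^{n/2}\le2^{rn/2}\le\prod_{i\in D}e^{Ty_i^2/20}$.

Let $\iota$ be the number of pairs $i<l$ with $\mu_i>\mu_l$. We use \eqref{cross} also for the $S$-factors in $b$; each variable occurs in at most $n$ of these factors. Since $n^{7/6}\ell\le C\sqrt n$, we obtain
\[
 \|\mathcal F(t)\|\le e^{-\pi\epsilon\iota}\prod_{i\in B}e^{Ty_i^2/4+C\sqrt n}\prod_{l\in D}Ce^{-3Ty_l^2/5+C\sqrt n|y_l|},
\]
with an additional factor $e^{C\sqrt n}$ if $w\ne1$.

The distribution $\varrho-\delta_0$ is the ninth derivative of an integrable function. We integrate by parts nine times in each $t_l$ in \eqref{Dterm} and use Cauchy's estimate with radii $\ell$. This gains a factor $C(T\ell)^{-9}\le Cn^{-3}$ for each $l\in D$. After taking the $L^2$ norm in $\te_D$, each $l\in D$ contributes at most $Cn^{1/2}\ell^{-1/2}n^{-3}\le Cn^{-2}$, so the sum over $D$ contributes $(1+Cn^{-2})^n$. For $B=\emptyset$ and $w=1$, the term $D=\emptyset$ is $\psi_I$, and the first claim follows.

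Finally we restore the factors left out. We have $|Q(z_i-\te_i')|\le CTe^{8T-9Ty_i^2/10}$ and $|e^{i\kappa_i(z_i-\te_i')}|=e^{-\kappa_i\im z_i}$. Furthermore,
\[
 \sum_i\Big(i-\frac{n+1}2\Big)\mu_i=\frac12\sum_{i<l}(\mu_l-\mu_i)\ge\frac\pi{16}\,j(n-j)-\pi\iota .
\]
By \eqref{kappa} and $n-j\ge n/5$,
\[
 \sum_{i\in B}\kappa_i\im z_i\ge\Big(\frac\pi{80}-\frac1{200}\Big)\epsilon nj-\frac{Cnj}M-\pi\epsilon\iota .
\]
The terms with $\iota$ cancel, and the remaining Gaussians in $y_i$ are bounded by $Ce^{-(\re z_i)^2}$. Since $8T=\epsilon n/250$ and $\frac\pi{80}-\frac1{200}-\frac1{250}>\frac1{50}$, the second claim follows for large $M$.
\end{proof}

\noindent{\em Passing to a subspace.}
Consider on $\C^d$ the positive quadratic form
\[
 \mathfrak q(v):=\sum_{\mu,w}e^{\epsilon nj/40}\int\Big\|w\sum_Iv_IF_\mu^I(z_B)\Big\|^2\prod_{i\in B}e^{(\re z_i)^2}d^2z_i .
\]
Here $w$ runs through the three weights of Lemma \ref{smooth}, and the integral is over the strips $|\im z_i-\mu_i|\le1/100$. There are at most $(Cn)^j$ vectors $\mu$ with given $j$, so $\mathfrak q$ has trace at most $de^{o(n)}$. Hence there is a projection $\Pi$ of rank at least $9d/10$ on whose range $\mathfrak q(v)\le e^{o(n)}|v|^2$. For such $v$, the mean value inequality gives
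\begin{equation}\label{point}
 \Big\|w\sum_Iv_IF_\mu^I(\te_B+i\mu_B)\Big\|\le C^je^{-\epsilon nj/80+o(n)}\,|v|\prod_{i\in B}e^{-\te_i^2/4}.
\end{equation}

Define $\mathsf X,\mathsf E:\C^d\to\Hil_n$ by $\mathsf Xv=\sum v_I[f_I]$ and $\mathsf Ev=\sum v_I\psi_I$. To evaluate $[f_I]$ at $\te+i(\la-\la_0)$, group the permutations in \eqref{Pn} according to the slots of $f_I$ which the stray variables occupy. There are at most $n^j$ groups. Each gives some $F_\mu^I$, multiplied by a function of the stray variables which is independent of $I$ and has modulus at most $1$. Also, $e^{-s\mathsf M/2}\le e^{-sH_+/2}+e^{-sH_-/2}$. So \eqref{point} shows that the columns of $\mathsf X\Pi$ satisfy \eqref{mixed} for the shifts $\la-\la_0$, with $c=\epsilon/90$.

\medskip\noindent{\em Localizing the boost.}
Let $\Lambda:=C'n^2/M$ and $G:=\pi^{-1/2}\int_{-\Lambda}^\Lambda e^{-(K-k)^2}dk$, so that $0\le G\le1$. By \eqref{Kpsi}, a suitable $C'$, independent of $M$, gives $\langle\psi_I,G\psi_I\rangle\ge9/10$. By Lemma \ref{smooth},
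\[
 |\Tr\mathsf E^*G\mathsf X\Pi|\ge\Tr\mathsf E^*G\mathsf E\Pi-Cd/n\ge d/2 .
\]
Hence there is a $k_0\in[-\Lambda,\Lambda]$ with $|\Tr\mathsf E^*e^{-(K-k_0)^2}\mathsf X\Pi|\ge d/n^3$. We define the $\xi_I$ as the columns of
\[
 e^{-ik_0\sum\te_i/n}\,e^{-(K-k_0)^2}\,\mathsf X\Pi=e^{-K^2}\,e^{-ik_0\sum\te_i/n}\,\mathsf X\Pi .
\]
They lie in $[\EE_n]$. The Hilbert--Schmidt norm of $e^{sH/2}\mathsf E$ is $\sqrt d\,e^{sE/2+o(n)}$, so the Cauchy--Schwarz inequality gives the bound on $Z$ in \eqref{size}.

At the shift $\la-\la_0$, the phase factor increases $N$ by at most $e^{\pi\Lambda j/n}$, which is below $e^{\epsilon nj/180}$ for large $M$. The operator $e^{-K^2}$ is convolution with $e^{-t^2/4}/\sqrt{4\pi}$ along the diagonal of $\R^n$. The common shift by $i\la_0$ can therefore be moved onto this Gaussian. Since $N$ is a norm and is invariant under real boosts, \eqref{mixed} follows for all admissible $\la$. This proves Proposition \ref{lower}. \hfill$\square$

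\section{Application to Factorizing Theories}

We begin with the existence of local observables. The case $p=1$ of Proposition \ref{upper} would give it for $s>R_*$. The case $p=2$ gives it at half this distance.

\begin{proposition}\label{split}
If $S$ is tame and $2s>R_*$, then the inclusion $\M_s\subset\M$ is split, and $\A(\OO_s)\cong\M\,\bar\otimes\,\M_s'$.
\end{proposition}

\begin{proof}
For $A\in\M$ and $B\in\M'$,
\[
 \langle\Omega,B\,U_sAU_s^*\Omega\rangle=\langle J\Delta^{-1/4}B\Omega,\,\Xi(s)A\rangle .
\]
Insert \eqref{dec} with $p=2$. The sum gives a norm convergent series of normal product functionals. As $\mathsf T$ is Hilbert--Schmidt, the first term is the scalar product of a fixed vector in $\Hil\otimes\Hil$ with
\[
 (\Delta^{-1}\otimes\Delta)^{1/4}(B\otimes A)(\Omega\otimes\Omega).
\]
Now $\Delta^{-1}\otimes\Delta$ is the modular operator of $(\M'\bar\otimes\M,\Omega\otimes\Omega)$, so this term also extends to a normal functional on the tensor product.

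The vacuum therefore defines a normal state on $\M'\bar\otimes\M_s$, whose GNS representation is the multiplication map onto $\M'\vee\M_s$. The tensor product is a type III factor, so this map is an isomorphism and is unitarily implemented. This is the split property, and taking commutants gives the last claim.
\end{proof}

\begin{proposition}\label{trivial}
For every scattering function and $0<2s<R_*$, we have $\A(\OO_s)=\C1$.
\end{proposition}

\begin{proof}
Take $\xi_I$ and $Z$ from Proposition \ref{lower}, put $\Psi_I:=\Delta^{-1/4}\xi_I$, and define on $\DD$
\[
 X_n:=\frac1Z\sum_IU_sW(\Psi_I)U_s^*\cdot JW(\Psi_I)J .
\]
Then $\langle\Omega,X_n\Omega\rangle=1$. The adjoint $X_n^*$ has the same form, with $J\xi_I$ in place of $\xi_I$. We will show that
\begin{equation}\label{limit}
 \|X_n\Omega\|\to1,\qquad \|X_n\Phi\|\to0\quad\text{for }\Phi\in[\EE_r],\ r\ge1 ,
\end{equation}
so that $X_n\Omega\to\Omega$, and likewise $X_n^*\Phi\to0$. This suffices. Indeed, any $A\in\A(\OO_s)$ commutes with both factors of each term of $X_n$, in matrix elements on $\DD$. Hence
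\[
 \langle X_n^*\Phi,A\Omega\rangle=\langle A^*\Phi,X_n\Omega\rangle ,
\]
and in the limit $\langle\Phi,A\Omega\rangle=0$. So $A\Omega\in\C\Omega$, and $A\in\C1$ because $\Omega$ is separating.

To prove \eqref{limit}, let $\Phi\in[\EE_r]$ with $r\ge0$, where $\Phi=\Omega$ for $r=0$. Since $W(\Phi)$ commutes with $JW(\Psi_I)J$,
\[
 \|X_n\Phi\|^2=Z^{-2}\sum_{I,I'}\langle\Omega,W_1W_2W_3W_4W_5W_6\Omega\rangle .
\]
Here $W_4=U_sW(\Psi_I)U_s^*$, $W_5=W(\Phi)$ and $W_6=W(J\Psi_I)$, while $W_3,W_2,W_1$ are their adjoints with $I'$ in place of $I$.

By \eqref{zf}, this is a sum over at most $(n+1)^{15}$ diagrams. A diagram has six vertices, and a bundle of $m_{uv}$ lines joins the vertices $u<v$. The variable $\zeta$ of such a line enters the wave function at $v$ as $\zeta$, and the one at $u$ as $\zeta+i\pi$. At the vertex $v$, the bundles are arranged in the order of their other ends $v-1,\dots,1,6,\dots,v+1$. Two lines $\zeta,\zeta'$ with $u<u'<v<v'$ cross and give a factor $S(\zeta-\zeta')$. A vertex with $n_v$ lines carries the coefficient $(n_v!/\prod_um_{uv}!)^{1/2}$.

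We shift the variables of the bundle $uv$ to
\[
 \im\zeta=-\alpha_u-\alpha_v,\qquad(\alpha_1,\dots,\alpha_6):=\tfrac\pi8(-3,-2,-1,1,2,3).
\]
During this shift all $S$-factors stay in the closed physical strip, and the final crossing factors have imaginary parts in $[\frac\pi4,\frac{3\pi}4]$. The translations contribute $e^{is\sinh\zeta}$ for $u\in\{1,2\}$, $v\in\{3,4\}$, and $e^{-is\sinh\zeta}$ for $u\in\{3,4\}$, $v\in\{5,6\}$. These factors have modulus at most $1$ throughout. The Gaussian decay of the wave functions thus justifies the shift.

On the bundle $46$, the translations now give $e^{-sH}$. At vertex $4$ we find $\xi_I$, and at vertex $6$ we find $J\xi_I$, with imaginary parts
\[
 \tfrac\pi8(-4,-3,-2,0,1)\qquad\text{and}\qquad\tfrac\pi8(-1,0,2,3,4)
\]
on their five bundles. These shifts are admissible, and the entry $0$ belongs to the bundle $46$. At each of the two vertices we declare a largest bundle to be the main one, preferring $46$ in case of a tie. If $j_4,j_6$ are the numbers of stray variables, the two coefficients are together at most $n^{(j_4+j_6)/2}$. The half $\{1,2,3\}$ of the diagram is the mirror image of $\{4,5,6\}$ and is treated in the same way.

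Sum over $I$ and integrate over the bundle $46$, including its factor $e^{-sH}$ and its crossings. The only lines crossing it are those from vertex $5$ to the other half; denote their variables by $\eta$. The result is a function $\mathcal C_\eta$ of the remaining variables at the vertices $4$ and $6$. Bound all other crossing and translation factors by $1$. Apply the Cauchy--Schwarz inequality first to the bundles $45$, $56$ and their mirror images, and then to the lines joining the two halves. This bounds the diagram by a product of two factors, one for each half, of the form
\begin{equation}\label{half}
 \sqrt{r!}\;n^{(j_4+j_6)/2}\,\frac1Z\Big(\int d\eta\,\|\mathcal C_\eta\|_2^2\,\|\tilde\Phi(\cdot,\eta)\|_2^2\Big)^{1/2}.
\end{equation}
Here $\tilde\Phi$ is one of finitely many square integrable continuations of $\Phi$. Let $\la,\la'$ be the shifts at the vertices $4$ and $6$. There are three cases.

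(i) {\em The bundle $46$ is not the main one at one of the two vertices.} Its variables are then stray variables there. For fixed values of them, estimate the sum over $I$ by the operator norm of the family at that vertex times the Hilbert--Schmidt norm of the other family. Integration gives
\[
 \|\mathcal C_\eta\|_2\le\sqrt d\,N(\la,1)N(\la',1)\le\sqrt d\,e^{-cn(j_4+j_6)+o(n)} .
\]
By \eqref{size}, $\sqrt d/Z\le e^{-cn/2+o(n)}$. So \eqref{half} is exponentially small.

(ii) {\em The bundle $46$ is the main one at both vertices, and $j:=j_4=j_6\ge1$.} Estimating each term of the sum over $I$ separately,
\[
 \|\mathcal C_\eta\|_2\le d\,N(\la,e^{-s\mathsf M/2})N(\la',e^{-s\mathsf M/2})\le Z\,e^{-2cnj+o(n)} .
\]
Again \eqref{half} is exponentially small.

(iii) {\em $m_{46}=n$.} If $r=0$, then $\mathcal C=Z$. If $r\ge1$, all lines of vertex $5$ cross the bundle. Then $\mathcal C_\eta/Z$ is the mean of the product of the crossing factors with respect to the probability measure $Z^{-1}\sum_I|\xi_I|^2e^{-sH}d^n\te$. In particular $|\mathcal C_\eta|\le Z$. By \eqref{size} and \eqref{mixed}, the set $H>2E$ has measure at most $e^{-sE+o(n)}$. Outside of it, at least $n/2$ of the rapidities satisfy $\cosh\te_l\le4\mathsf e$. Since $|S|<1$ in the open strip, $\mathcal C_\eta/Z\to0$ for each $\eta$. By dominated convergence, \eqref{half} tends to $0$.

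Exactly one diagram has both halves in case (iii). It equals $1$ if $r=0$ and tends to $0$ if $r\ge1$. The sum of all other diagrams is exponentially small. This proves \eqref{limit}.
\end{proof}

Every double cone is a Poincar\'e transform of some $\OO_s$. We have therefore obtained the following description of the local algebras.

\begin{theorem}\label{main}
Let $S$ be a scattering function with critical length $R_*$, and let $s>0$.
\begin{itemize}
\item[a)] If $s<R_*/2$, then $\A(\OO_s)=\C1$. In particular, $\M_s\subset\M$ is not split and $\Xi(s)$ is not nuclear.
\item[b)] If $S$ is tame, then $R_*<\infty$. For $s>R_*/2$, the inclusion $\M_s\subset\M$ is split and $\A(\OO_s)$ is a type III$_1$ factor with cyclic vector $\Omega$. For $s>R_*$, the map $\Xi(s)$ is nuclear.
\item[c)] The following are equivalent: $\Xi(s)$ is nuclear for all $s>0$; $\A(\OO_s)\ne\C1$ for all $s>0$; $S$ is one of the functions \eqref{list}. In this case every $\Xi(s)$ is $p$-nuclear for all $0<p\le1$, and every double cone algebra is the hyperfinite type III$_1$ factor.
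\end{itemize}
\end{theorem}

\begin{proof}
Nuclearity of $\Xi(s)$ implies the split property \cite{BDL}, and the split property implies $\A(\OO_s)\cong\M\bar\otimes\M_s'$. So a) follows from Proposition \ref{trivial}.

Part b) combines Lemma \ref{TBA}\,b) with Propositions \ref{upper} and \ref{split}. That the split property at all distances above some bound makes $\Omega$ cyclic for the corresponding double cones is the argument of \cite[Sect.~2]{L08}; see also \cite[Thm.~3.4]{AL}.

The functions \eqref{list} are tame, so c) follows from a), Lemma \ref{TBA}\,a) and Proposition \ref{upper}. Nuclearity at all distances implies hyperfiniteness by \cite{BL}.
\end{proof}

We give two examples. For $S(\te)=\sigma e^{ia\sinh\te}$ with $a>0$, the $T\bar T$ deformation of a constant S-matrix, one has $\varphi=\frac a{2\pi}\cosh$. The minimal solution of \eqref{tba} is even and hence of the form $g(-r\cosh)$, as in \cite[Sect.~2]{CFLNZ}. These models are not regular, but they do contain local observables, and the minimal width is
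\[
 \frac{R_*}2=\frac12\min_{r>0}\Big(r+\frac a{2\pi}\int d\te\,\cosh\te\;g(-r\cosh\te)\Big).
\]

Next, let $S$ be the Blaschke product in $\sinh\zeta$ with zeros of multiplicity $N_k\ge\exp(e^{2k})$ at $\pm\sinh k+i2^{-k}/N_k$, $k\ge1$. Then $\int_{k-1}^{k+1}\varphi\ge N_k/2$ for large $k$. So $\varphi*g(-R\cosh)$ is infinite on $[-1,1]$ for every $R$, and $R_*=\infty$. In this model all double cone algebras are trivial. Some assumption on $S$ is therefore necessary in part b).

\section{Conclusions}

Among the scalar models without bound states, the free field, the Ising model and the sinh-Gordon and staircase models are the only ones with observables in every double cone. All other tame scattering functions lead to local theories with a minimal length, whose value is determined by the TBA equation. Since the vacuum is cyclic for their larger double cones, the analysis of collision states in \cite[Sect.~6]{L08} applies to them as well.

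Three questions are left open. We have not decided whether $\A(\OO_s)$ is trivial at $s=R_*/2$ itself. When $R_*>0$, the threshold for the nuclearity of $\Xi(s)$, as opposed to the split property, has only been located in the interval $[R_*/2,R_*]$. Finally, for scattering functions which are not tame and have $R_*<\infty$, we have proved the absence of observables below $R_*/2$, but not their existence above it.

\end{document}
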